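# Convexity of mass and Bridgeland's conjecture for K3 surfaces of higher Picard rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the distinguished component of the space of stability conditions is contractible for every projective K3 surface of Picard rank two. We also prove Bridgeland's conjecture on derived autoequivalences in full for every projective K3 surface whose algebraic Mukai lattice contains no root sublattice $A_2$. Such surfaces exist in every Picard rank from 1 to 10.

## 1. Results

Let $X$ be a complex projective K3 surface of Picard rank $\rho$. Put $D=D^b(X)$, and let $\Lambda$ be the algebraic Mukai lattice, of signature $(2,\rho)$. A *root* is a class $\delta\in\Lambda$ with $\delta^2=-2$.

Identify $x+iy\in\Lambda\otimes\mathbb C$ with the charge $Z=(x+iy,\cdot)$. Among the charges for which $x,y$ span a positive definite plane, let $\mathcal P^+$ be the component containing $\exp(i\omega)$ for $\omega$ ample. Let $\mathcal P_0^+\subset\mathcal P^+$ consist of the charges vanishing on no root.

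Bridgeland [Br] constructed a component $\operatorname{Stab}^\dagger(X)$ of the space of stability conditions. It contains the stability conditions for which all point sheaves are stable of the same phase. He proved that $\operatorname{Stab}^\dagger(X)\to\mathcal P_0^+$ is a normal covering.

**Conjecture** [Br, Conjecture 1.2].

1. $\operatorname{Stab}^\dagger(X)$ is simply connected.
2. Every autoequivalence of $D$ preserves $\operatorname{Stab}^\dagger(X)$.

Together these statements determine the autoequivalence group through an exact sequence
$$1\to\pi_1(\mathcal P_0^+)\to\operatorname{Aut}D\to\operatorname{Aut}^+H^*(X,\mathbb Z)\to1.$$

**Previous results.** Bayer and Bridgeland [BB] proved the conjecture, and contractibility, for $\rho=1$. They note that their argument depends on a property special to that rank. Huybrechts, Macrì and Stellari [HMS] treated generic twisted and generic non-projective K3 surfaces. Local analogues for ADE configurations are in [ST, BT]. To my knowledge, neither part was known for any untwisted projective K3 surface with $\rho\ge2$.

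Call $\Lambda$ *$A_2$-free* if no two roots have pairing $1$.

**Theorem A.** If $\rho=2$, or if $\Lambda$ is $A_2$-free, then $\operatorname{Stab}^\dagger(X)$ is contractible. In particular, part 1 holds and $\pi_1(\mathcal P_0^+)$ embeds in $\operatorname{Aut}D$.

**Theorem B.** If $\Lambda$ is $A_2$-free, then part 2 also holds, so the whole conjecture holds for $X$. Moreover, every spherical object is stable for some stability condition in $\operatorname{Stab}^\dagger(X)$.

For examples, suppose $\operatorname{NS}(X)=N(p)$, where $N$ is even and $p\equiv2\pmod3$ is prime. Modulo $p$ and its radical, the quadratic form $v^2/2$ is a hyperbolic plane, whereas $a^2-ab+b^2$ is anisotropic. So $\Lambda$ is $A_2$-free. Every even hyperbolic lattice of rank at most 10 is a Néron–Severi lattice of a K3 surface [Mo]. This gives infinitely many families in each of these ranks. It includes the K3 cover of a very general Enriques surface.

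I do not prove part 2 when $\Lambda$ contains $A_2$. I do not prove part 1 when $\rho\ge3$ and $\Lambda$ contains $A_2$.

**Method.** Sekiya and Yamaura [SY] showed that wall-crossing for modules over a preprojective algebra is effected by derived autoequivalences. These reflection functors tilt at a simple module, satisfy the braid relations, and reflect dimension vectors. We use this as the local model where spherical objects become massless, and apply it to objects that are not semistable. The reflection formula then acquires a nonnegative correction, (7) below. Positivity of this kind makes the mass of an object convex along geodesics in a completed period domain.

Section 5 refines Mukai's lemma. The use of the middle column of a hyper-Ext spectral sequence comes from Ishii and Uehara [IU]. Mass functions and massless boundary points are studied in [BDL, BPPW]. Lemma 7 is related to the framed two-point estimate in [OAI], although no result of that paper is used.

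## 2. Background

Write $\hom^n(E,F)=\dim\operatorname{Hom}(E,F[n])$. Put $\chi(u,u')=-(u,u')$, and define $\langle w,w'\rangle=\chi(w,\overline{w'})$ on $\Lambda\otimes\mathbb C$. Stable objects satisfy $v^2\ge-2$. We use the following results.

**(B1)** [BM, §§6–7]. For $\sigma\in\operatorname{Stab}^\dagger(X)$, every root is the class of a semistable object, which is stable if $\sigma$ is generic. For $v$ primitive isotropic and $\sigma$ generic, the stable objects of class $v$ and fixed phase form a projective K3 surface with a twisted universal family.

**(B2)** [BB, §2]. An object $E$ with $\operatorname{Hom}^{<0}(E,E)=0$ and $\hom^1(E,E)=2$ has at most one non-spherical stable factor, counted with multiplicity.

**(B3)** [ST]. The twists along an $A_2$-configuration $S_1,S_2$ of 2-spherical objects satisfy the braid relation. A braid fixing both $S_i$ up to isomorphism is trivial.

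**(B4)** Ekeland's principle [Ek]. Let $f\ge0$ be lower semicontinuous on a complete metric space. Its *slope* at $q$ is $\limsup_{q'\to q}(f(q)-f(q'))^+/d(q,q')$. For any $q$ and $\lambda>0$, there is a point $q'$ of slope at most $\lambda$ with $f(q')\le f(q)-\lambda d(q,q')$.

Let $\mathfrak D=\mathcal P^+/GL_2^+(\mathbb R)$ be the symmetric space of positive planes $\Pi$. We represent a plane by a charge with $x,y$ orthonormal. The tangent space is $\operatorname{Hom}(\Pi^\perp,\mathbb C)$, with the norm induced by $\chi$. After rotating the frame, a geodesic has the form
$$x_r=\cosh(ar)x+\sinh(ar)e,\qquad y_r=\cosh(a'r)y+\sinh(a'r)e',\tag{1}$$
with $e,e'\in\Pi^\perp$. The functions $|(x_r,u)|$ and $|(y_r,u)|$ are convex, so $|Z_r(u)|$ is convex for every $u$.

Let $\mathfrak D_0$ be the complement of the *mirrors* $Z(\delta)=0$. Then
$$\mathfrak M=\operatorname{Stab}^\dagger(X)/\widetilde{GL}{}_2^+(\mathbb R)$$
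is a connected covering of $\mathfrak D_0$, homotopy equivalent to $\operatorname{Stab}^\dagger(X)$.

Call a charge *orthogonal* if the roots it kills are $\pm\delta_1,\dots,\pm\delta_k$ with the $\delta_i$ pairwise orthogonal. We allow $k=0$. Assume from now on the hypothesis of Theorem A. Then every point of $\mathfrak D$ is orthogonal, except, when $\rho=2$, for a discrete set of *$A_2$ points*.

Let $\widetilde{\mathfrak D}$ be the universal cover of $\mathfrak D_0$, and $\widehat{\mathfrak D}$ its metric completion. Points of $\widetilde{\mathfrak D}$ are called *regular*.

**(B5)** Allcock [Al] proves the following. Suppose that the complement of each tangent arrangement is aspherical, and that the completion of its universal cover is CAT(0). Then $\widehat{\mathfrak D}$ is CAT(0), the local fundamental groups inject, and $\widetilde{\mathfrak D}$ is contractible.

These hypotheses hold here. At orthogonal points, the completed cover is the product of a Euclidean space and $k$ flat cones of infinite angle. At $A_2$ points, asphericity is classical, and the CAT(0) property is the theorem of Panov and Petrunin for quotients of $\mathbb C^2$ [PP].

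A small ball in $\widehat{\mathfrak D}$ is swept out by lifts of radial geodesics. After rescaling, it converges to the corresponding cone.

## 3. Mass near the boundary

Let $E$ have Harder–Narasimhan (HN) factors $A_j$, of phases $\phi_j$. Put
$$m=\sum_j|Z(A_j)|,\qquad w=\sum_je^{-i\pi\phi_j}v(A_j).$$
Thus the *mass* $m$ equals $Z(w)$. On $\widetilde{\mathfrak D}$ we compute it using orthonormal frames.

**Lemma 1.** The mass is differentiable, with $dm=\operatorname{Re}dZ(w)$. It is convex along any path on which all the functions $|Z(u)|$ are convex.

*Proof.* For $Z'$ near $Z$, the new HN filtration refines the old one. The new factors of $A_j$ have phases within $\epsilon=O(\|Z'-Z\|)$ of $\phi_j$. Hence
$$\sum_j|Z'(A_j)|\le m'\le\frac1{\cos\pi\epsilon}\sum_j|Z'(A_j)|.$$
This gives the derivative. It also gives, at every point of the path, a local convex minorant touching $m$. ∎

Along a path, the derivative of $\log m$ is therefore a weighted average of derivatives of $\log|Z(u)|$ over stable classes $u$. Similarly, the distance between the slicings at the endpoints is at most
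$$\frac1\pi\int\sup_{u\ne0,\ u^2\ge-2}|d\arg Z(u)|.\tag{2}$$

Fix $Z_0\in\mathcal P^+$, and let $L$ be the real span of the roots it kills. A nonzero class with $u^2\ge-2$ is *light* if $Z_0(u)=0$, and *heavy* otherwise. Light classes are roots. Since $\ker Z_0$ is negative definite, there is a constant $C$ such that
$$\|u\|\le C|Z(u)|\quad\text{for all heavy $u$ and all $Z$ near }Z_0.\tag{3}$$

A *germ* at $Z_0$ is a lift to $\operatorname{Stab}^\dagger(X)$ of the universal cover of $B\cap\mathcal P_0^+$, where $B$ is a small ball about $Z_0$. A *regular direction* $\tau$ is a point of the universal cover of
$$\{\zeta\in\operatorname{Hom}(\Lambda,\mathbb C):\zeta(\delta)\ne0\text{ for every light }\delta\}.$$
Given a germ and $\tau$ over $\zeta$, an analytic arc $Z_r$ with initial velocity $\zeta$ lifts to an arc $\sigma_r$ for small $r>0$.

**Lemma 2.** Fix an object $E$ and a germ.

(a) The HN filtration and stable factors of $E$ along $\sigma_r$ are constant for small $r$. Their phases have limits as $r\to0$.

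(b) The filtration obtained by grouping factors of equal limit phase depends only on $\tau$. So does $w(\tau)=\lim w$. The derivative of $m$ at $r=0$ is $\operatorname{Re}\zeta(w(\tau))$.

(c) The class modulo $L$ of the piece with a given limit phase is independent of $\tau$. Hence so are the limit phases of heavy factors, the limit mass $m_0$, and the projection $w_0$ of $w(\tau)$ to $L^\perp\otimes\mathbb C$.

(d) Along all short straight or geodesic rays of unit speed, $m_0\le e^{Cr}m(\sigma_r)$, with $C$ independent of the ray.

*Proof.* By (3), the logarithmic derivative of $|Z_r(u)|$ is bounded for heavy $u$. For light $u$ it is positive. This proves (d), and shows that the mass stays bounded as $r\to0$.

Only finitely many stable classes can therefore occur. By analyticity, any two of their charges are collinear for all small $r$ or for none. Stability is open, so the filtration is locally constant in $r$. This proves (a).

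By (2), the slicings along two arcs with the same direction have distance tending to zero. This gives the independence in (b). The derivative is computed factor by factor.

If $\tau'$ is near $\tau$, then (2) shows that its limit filtration refines that of $\tau$, with nearby phases. Masses are locally bounded uniformly in the direction, so the heavy classes range over a finite set. Their limit phases therefore cannot move. Thus the classes in (c) are locally constant, hence constant. ∎

We extend $m$ to $\widehat{\mathfrak D}$ by the values $m_0$. By (d), the extension is lower semicontinuous. Every point is a limit of regular points whose masses converge to its mass.

We also need flat *slices*. Suppose $\Pi$ is an $A_2$ point and $Z_0\in\mathcal P^+$ has kernel $L=\Pi^\perp$. The slice consists of the charges $Z_0+z$, with $z\in\operatorname{Hom}(L,\mathbb C)$ small and extended by zero on $\Pi$. Removing the mirrors, passing to the universal cover and completing gives a ball about the apex of a CAT(0) cone $Y$. All points other than the apex are orthogonal. On a slice we use the mass of $Z_0+z$ without normalising, and extend it in the same way.

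In $\widehat{\mathfrak D}$ and in slices, $m$ is convex and continuous on short radial segments from any point. For regular segments this follows from Lemma 1. The general case follows by approximation and lower semicontinuity.

## 4. Convexity at orthogonal points

Let $E,F$ have HN factors $A_j,B_l$. Represent them as twisted complexes over a minimal $A_\infty$-model of these factors. Then $\operatorname{Hom}^*(E,F)$ is the cohomology of
$$C(E,F)=\bigoplus_{j,l,n}\operatorname{Hom}(A_j,B_l[n]).$$
Give each summand the *jump* $s=\phi(B_l)+n-\phi(A_j)$. Semistability and Serre duality give $0\le s\le2$ for nonzero summands.

The $n$-ary $A_\infty$-operation adds the jumps of its inputs and then adds $2-n$. Every connecting map of an HN twisted complex has jump greater than $1$. It follows that the differential raises jumps by more than $1$. Also, the product of homogeneous elements is their ordinary composite plus terms of larger jump.

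Filter by the subcomplexes $C_{\ge s}$. A finite-dimensional filtered complex splits into one-dimensional complexes and acyclic two-dimensional complexes. We call these *singles* and *pairs*. A pair has jumps $s$ and $1+e$, where $0\le s<e\le1$. Counting dimensions gives
$$\langle w(E),w(F)\rangle=\sum_{\text{singles}}e^{i\pi s}+\sum_{\text{pairs}}(e^{i\pi s}-e^{i\pi e}).\tag{4}$$
Every pair contributes a positive real part.

Let $S$ be stable and spherical. Composition into $\operatorname{Hom}^2(S,S)$ pairs $C(E,S)$ with $C(S,E)$. This pairing vanishes when the jumps add to more than $2$, and is the Serre pairing when they add to $2$. So the two filtered complexes are dual, with $s$ corresponding to $2-s$.

Now fix a germ at an orthogonal charge. By (B1) there is a semistable object $S_i$ of class $\delta_i$. Its stable factors are light by (3), so it is stable. The same reasoning shows that it stays stable throughout the germ. Every light stable object is a shift of some $S_i$, since $\chi(\delta_i,\delta_i)>0$.

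The limit phases $\theta_i$ of the $S_i$ range independently over $\mathbb R$. In particular, $\operatorname{Hom}^*(S_i,S_j)=0$ for $i\ne j$. By (2), $w(\tau)$ depends only on $\theta=(\theta_1,\dots,\theta_k)$. Put
$$h_i(\theta)=\lim_{r\to0}\operatorname{Re}\langle w(S_i),w(E)\rangle.$$
Lemma 2(b) gives the derivative of $m$ in the direction $\tau$ as
$$\operatorname{Re}\zeta(w_0)+\frac12\sum_i|\zeta(\delta_i)|\,h_i(\theta).\tag{5}$$

Write $[a]=\min(2,\max(0,a))$.

**Lemma 3.** For each $i$ there are constants $c_\alpha\in[-\infty,\infty]$ such that the limit jumps of the singles of $C(S_i,E)$ are $[c_\alpha-\theta_i]$. Consequently
$$h_i(\theta)+h_i(\theta')\ge0\quad\text{whenever }|\theta_i-\theta_i'|\ge1.$$

*Proof.* The singles record the filtration on $\operatorname{Hom}^*(S_i,E)$ induced by the HN truncations of $E$. By (2), their ordered limit jumps $s_\alpha(\theta)$ are continuous.

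Light factors contribute only jumps $0$ and $2$. So where $0<s_\alpha<2$, the number $s_\alpha+\theta_i$ is a heavy limit phase modulo $\mathbb Z$, and is locally constant. A continuous function $\mathbb R^k\to[0,2]$ with this property has the form $[c_\alpha-\theta_i]$.

By (4), $h_i(\theta)\ge\sum_\alpha\cos\pi[c_\alpha-\theta_i]$. Finally,
$$\cos\pi[c-\theta_i]=-\cos\bigl(\pi\min(1,|c-1-\theta_i|)\bigr).$$
The two minima for $\theta_i$ and $\theta_i'$ add to at least $1$, so the two terms have nonnegative sum. ∎

**Proposition 4.** In $\widehat{\mathfrak D}$ and in slices, $m$ is convex along every geodesic consisting of orthogonal points.

*Proof.* Work in a small convex ball, and first suppose that the endpoints are regular. Near any of its points, the geodesic consists of two radial segments. Their directions form a geodesic in the tangent cone.

That cone is a product, and a geodesic projects to a constant-speed geodesic in each factor. The two outgoing velocities $\zeta,\zeta'$ therefore satisfy
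$$(\zeta+\zeta')|_{L^\perp}=0,\qquad|\zeta(\delta_i)|=|\zeta'(\delta_i)|.$$
So if one direction is regular, the other is too. In that case we also have $|\theta_i-\theta_i'|\ge1$ for all $i$.

Thus the geodesic has only finitely many non-regular points. Between them, Lemma 1 applies. At each of them, the two outgoing derivatives have nonnegative sum, by (5) and Lemma 3. This proves convexity.

For arbitrary endpoints, approximate them by regular points with converging masses. Geodesics in a CAT(0) space depend continuously on their endpoints, and $m$ is lower semicontinuous. ∎

## 5. A lower bound for the slope

Call $G$ *admissible* if the following conditions hold:

- $\operatorname{Hom}^{<0}(G,G)=0$, $\operatorname{Hom}(G,G)=\mathbb C$, and $\hom^1(G,G)\le2$.
- No nonzero element of $\operatorname{Hom}^1(G,G)$ factors through a light stable object of an orthogonal germ.

Spherical objects are admissible.

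Consider an orthogonal point of $\widehat{\mathfrak D}$ or of a slice. Let $\Pi$ be its plane in the first case, and the plane of the apex in the second. Let $w_\Pi$ be the component of $w_0(G)$ in $\Pi\otimes\mathbb C$.

**Proposition 5.** If $G$ is admissible and has positive mass at this point, then the slope of its mass satisfies
$$\operatorname{slope}^2\ge2-\hom^1(G,G)+|w_\Pi|^2.$$

*Proof.* Work along a regular ray, with $r$ small.

**Step 1: composition through light objects is injective.** Let $A,B$ be shifts of HN factors of $G$, with $\phi(A)\le\phi(B)$ and with limit phases differing by less than $1$. Let $S$ run over the light stable objects with phases between these two. We claim that
$$\bigoplus_S\operatorname{Hom}(A,S)\otimes\operatorname{Hom}(S,B)\longrightarrow\operatorname{Hom}(A,B)$$
is injective.

Choose a heart whose phase interval contains both limit phases in its interior. Consider the image $I$ of
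$$A\to T=\bigoplus_S\operatorname{Hom}(A,S)^*\otimes S.$$
Its phases lie in $[\phi(A),\phi(B)]$. Its imaginary charge relative to this heart is at most that of $T$, which is $O(r)$. So $I$ has mass $O(r)$, and all its stable factors are light. It is therefore a direct sum of the objects $S$, and the definition of $T$ forces $I=T$.

Dually, $\bigoplus_S\operatorname{Hom}(S,B)\otimes S\to B$ is injective. The claim follows.

**Step 2: a lower bound for $\langle w,w\rangle$.** Let $f_i$ be the sum over pairs in (4) for $C(S_i,G)$. We show that, in the limit,
$$\langle w,w\rangle\ge2-\hom^1(G,G)+\frac12\sum_i|f_i|^2.\tag{6}$$

The complex $C(G,G)$ has $2+\hom^1(G,G)$ singles. The single in degree two has jump $2$, since it is represented by a degree-two endomorphism of the last HN factor with nonzero trace.

For $0<t<1$, let $N(t)$ be the dimension of the image of $\{c:dc\in C_{>1+t}\}$ in $C/C_{\ge t}$. It counts the singles with $s<t$ and the pairs with $s<t<e$. So (4) gives
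$$\langle w,w\rangle\ge-\hom^1(G,G)+\pi\int_0^1N(t)\sin\pi t\,dt.$$
The identity contributes $1$ to $N(t)$, and hence $2$ to the last term.

Take two pairs $J=(s,1+e)$ and $J'=(s',1+e')$ of $C(S_i,G)$. The dual of $J'$ has jumps $(1-e',2-s')$. Multiply its first generator by the first generator of $J$. The product has jump $1+s-e'$. Its differential has jump at least $\min(2+e-e',2+s-s')$. It therefore contributes to $N(1-u)$ when
$$\max(0,e'-e,s'-s)<u<e'-s.$$

For fixed $u>0$ and small $r$, Step 1 shows that these products have independent leading terms. They are also independent of the identity, because $G$ has a heavy factor.

Let $\Gamma(J,J')$ be the integral of $\pi\sin\pi u$ over the displayed interval. Write $\mathrm c(a)=\cos\pi a$. Expanding $|f_i|^2$, we see that (6) follows from
$$\Gamma(J,J')+\Gamma(J',J)\ge\mathrm c(s-s')+\mathrm c(e-e')-\mathrm c(e'-s)-\mathrm c(e-s').$$

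To check this, assume $s\le s'$. If $e'\le e$, equality holds. Otherwise let $a\ge a'$ be the numbers $e'-e$ and $s'-s$ in decreasing order. Then $\Gamma(J,J')=\mathrm c(a)-\mathrm c(e'-s)$, so we need
$$\Gamma(J',J)\ge\mathrm c(a')-\mathrm c(e-s').$$
If $e>s'$, the left side is $1-\mathrm c(e-s')$. If $e\le s'$, the right side is nonpositive, because $a'\ge s'-e$. This proves (6).

**Step 3: choice of direction.** Fix $i$. We claim that the constants $c_\alpha$ of Lemma 3 are finite and lie in an interval of length $1$.

Suppose that two singles of $C(S_i,G)$ have limit jumps differing by more than $1$. Multiply the lower one by the dual of the higher one. By Step 1 this is a cocycle with a nonzero leading term of jump less than $1$. Boundaries have jump greater than $1$, so we obtain a nonzero class in $\operatorname{Hom}^*(G,G)$ factoring through a shift of $S_i$.

This class cannot have degree $0$, since $G$ has a heavy factor. It cannot have degree $1$, by admissibility. It cannot have degree $2$, since that class has jump $2$. This is a contradiction.

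It remains to exclude the cases where all $c_\alpha$ equal $-\infty$ or all equal $+\infty$. In the first case, let $\theta_i\to-\infty$ with the other $\theta_j$ fixed. The singles of jump $0$ force the lowest phase of $G$ to tend to $-\infty$. Heavy limit phases are fixed, and $\operatorname{Hom}^*(G,S_j)$ is finite-dimensional. So the last stable factor is eventually a shift of $S_i$. The projection onto it is dual to a single of jump $2$, a contradiction. The second case is dual. This proves the claim.

We can now write $\sum_\alpha e^{i\pi c_\alpha}=R_ie^{i\pi c}$, with $R_i\ge0$ and $c$ in the same interval. Choose $\theta_i=c-1$. The singles then contribute exactly $-R_i$ to (4). If there are no singles, choose any $\theta_i$ and put $R_i=0$.

**Step 4: conclusion.** With these choices,
$$\langle w,w\rangle=\langle w_0,w_0\rangle+\frac12\sum_i|f_i-R_i|^2,\qquad h_i=\operatorname{Re}f_i-R_i.$$
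Put $h_i^-=\max(0,-h_i)$. Since $R_i\operatorname{Re}f_i-\frac12R_i^2\ge-\frac12(h_i^-)^2$, inequality (6) gives
$$\langle w_0,w_0\rangle+\frac12\sum_i(h_i^-)^2\ge2-\hom^1(G,G).$$
Write $w_0=w_\Pi+w'$, so that $\langle w_0,w_0\rangle=|w'|^2-|w_\Pi|^2$. Taking the infimum of (5) over unit regular directions with the chosen $\theta$ gives
$$\operatorname{slope}^2\ge|w'|^2+\frac12\sum_i(h_i^-)^2.$$
The proposition follows. ∎

## 6. The $A_2$ points

Let $b\in\widehat{\mathfrak D}$ be an $A_2$ point, with charge $Z_0$ and $L=\ker Z_0$. Let $G$ be spherical with $v(G)\notin L$. Rotate $Z_0$ so that $\operatorname{Im}Z_0$ vanishes on no class outside $L$. Then no heavy limit phase is an integer.

**Proposition 6.** There is no geodesic through $b$ along which the mass of $G$ is less than $m(b)$ just before $b$ and at most $m(b)$ just after $b$.

### 6.1 Reflection functors

A *chamber* is a component of the set of regular directions in $Y$ for which $\operatorname{Im}z$ vanishes on no root. After choosing a base chamber, the chambers are labelled by the braid group $B_3=\langle T_1,T_2\rangle$. Passing the charge of the $i$th simple root through the positive or negative real axis changes $\beta$ to $\beta T_i^{-1}$ or $\beta T_i$, respectively.

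The purely imaginary unit directions in a chamber form an arc of length $\pi/3$. Its endpoints are the two fundamental weight directions. These arcs form a graph in the link of $Y$. The vertex of type $i$ of the chamber $\beta$ corresponds to the coset $\beta\langle T_j\rangle$, where $\{i,j\}=\{1,2\}$.

For a direction in the chamber $\beta$, consider the cohomology objects of $G$ in the heart of phases $(0,1]$, for small $r$. They depend only on the chamber. Add their classes without signs, and project the sum to $L$. Let $\xi_1(\beta),\xi_2(\beta)\in\frac13\mathbb Z$ be its coordinates in the simple roots of the chamber.

**Lemma 7.** The number $\xi_i(\beta)$ depends only on the vertex of type $i$ of $\beta$. Any two vertices with negative values are at distance at most $2\pi/3$.

*Proof.* **Step 1: a finite-length model.** Fix a purely imaginary direction $iy$ in the base chamber. Along the rays in the directions $(\cot\pi\theta+i)y$, the heart of phases $(0,1]$ is independent of $\theta\in[\frac1n,1-\frac1n]$, for any fixed $n$ and small $r$. Its light stable objects have phase $\theta$. There are exactly two of them, $S_1$ and $S_2$, with the simple roots $\delta_1,\delta_2$ as classes. They exist by (B1), and a third would have positive Euler pairing with one of them. They form an $A_2$-configuration.

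Take a cohomology object of $G$ in this heart. Choose $\theta$ below all its heavy phases and remove its light HN quotient. Then choose $\theta$ above all its heavy phases and remove the light HN subobject of what remains. By Lemma 2(c), this leaves an object $A$ of the heart with
$$\operatorname{Hom}(S_i,A)=\operatorname{Hom}(A,S_i)=0.$$
Let $A_l$ be the nonzero objects obtained from the different cohomological degrees.

Take a strictly unital minimal $A_\infty$-model on $S_1,S_2$ and the $A_l$. Discard all degree-zero morphisms except scalar identities. This is an $A_\infty$-subcategory, since operations on inputs of positive degree have degree at least $2$.

Adjoin objects $P_1,P_2$ with $\operatorname{Hom}^*(P_i,P_i)=\mathbb C$, and degree-one arrows $S_i\to P_i\to S_i$. Declare their composite to be a generator of $\operatorname{Hom}^2(S_i,S_i)$. There are no other new morphisms, and all other new operations on non-identities are zero. The $A_\infty$-relations hold because there are no morphisms of degree at least $3$.

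Let $\mathcal T$ be the triangulated category of twisted complexes. It has a bounded t-structure whose heart $\mathcal H$ has finite length, with the generators as simple objects. Morphisms between objects of $\mathcal H$ lie in degrees $0,1,2$. Each $S_i$ satisfies Serre duality against every object, and so defines a twist $T_i$ of $\mathcal T$.

The subcategory $\mathcal T'$ generated by the $S_i$ and $A_l$ has an exact functor to $D$. This functor preserves morphisms to and from the $S_i$. On generators, it is injective in degree $0$ and bijective in all other degrees. So the successive extension classes of $G$ lift, and $G$ is the image of an object $\widetilde G\in\mathcal T'$.

**Step 2: the reflection formula.** The functors $T_i^{\pm1}$ shift $S_i$ and send the other simples to their universal extensions with $S_i$. So $T_i^{\pm1}\mathcal H$ are the two tilts of $\mathcal H$ at $S_i$, as for the reflection functors of [SY].

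Let $M$ be the direct sum of the cohomology objects of $E\in\mathcal T$. A tilt moves $q$ copies of $S_i$ into adjacent degrees, where $q$ is $\hom^0(M,S_i)$ or $\hom^0(S_i,M)$. The total cohomology of $T_i^{\pm1}E$ therefore has class
$$[M]-\chi(S_i,M)[S_i]+2q[S_i].\tag{7}$$

These tilts agree with wall-crossing in $D$. When a simple light object $S$ reaches phase $0$, a cohomology object $N$ of $G$ has phase-zero quotient $\operatorname{Hom}(N,S)^*\otimes S$. Its kernel stays in the heart, because heavy limit phases are not integers. This is the torsion decomposition defining the tilt. The case of phase $1$ is dual, and the same reasoning applies to the light simples themselves.

By induction, the cohomology objects of $G$ in the chamber $\beta$ are the images of those of $\widetilde G$ for $\beta\mathcal H$. On $\mathcal T'$, the dimension of $\operatorname{Hom}^*(P_i,-)$ counts the composition factors $S_i$ in total cohomology. Hence
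$$\xi_i(\beta)=\alpha_i+\dim\operatorname{Hom}^*(\beta P_i,\widetilde G),\tag{8}$$
where $\alpha_1\delta_1+\alpha_2\delta_2$ is the projection of $\sum_lv(A_l)$ to $L$. Since $T_jP_i=P_i$ for $j\ne i$, this depends only on the vertex.

**Step 3: comparison with a minimum.** Suppose some vertex is negative. By (8), there is a vertex of least value. Among the chambers containing it, choose one whose other vertex has least value. Translating $\widetilde G$ and relabelling, we may assume this is the base chamber, with $\xi_2<0$ the least value.

Let $M$ be the total cohomology of $\widetilde G$, and put $\kappa=\max(0,\xi_1-\xi_2/2)$. Minimality and (7) give
$$\hom^0(S_1,M)\ge\kappa,\qquad\hom^0(M,S_1)\ge\kappa.$$
Put $a_j=-\chi(S_j,[M]-\kappa[S_1])$. Since $\xi_2\le\xi_1-\kappa\le\xi_2/2$, we have $a_2\ge a_1\ge0$.

Let $M'$ be the total cohomology of $\beta P_i$. Its class is $[P_i]+n_1[S_1]+n_2[S_2]$. The spectral sequence from cohomology objects to $\operatorname{Hom}^*(\beta P_i,\widetilde G)$ has three columns, so its middle column survives. Left exactness of $\operatorname{Hom}^0$ and right exactness of $\operatorname{Hom}^2$ give
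$$\begin{aligned}\dim\operatorname{Hom}^*(\beta P_i,\widetilde G)&\ge\hom^1(M',M)\\&\ge-\chi(M',M)+\kappa\bigl(\hom^0(M',S_1)+\hom^2(M',S_1)\bigr)\\&\ge-\chi(M',[M]-\kappa[S_1]).\end{aligned}$$
The inverse Cartan matrix has diagonal entries $2/3$ and off-diagonal entries $1/3$. So (8) yields
$$\xi_i(\beta)\ge a_i\left(n_i-\tfrac23\right)+a_j\left(n_j-\tfrac13\right),\qquad\{i,j\}=\{1,2\}.$$
Since $a_2\ge a_1\ge0$, a negative value forces $n_2=0$.

**Step 4: identifying the vertices.** First, $\beta P_i\cong P_i$ implies $\beta\in\langle T_j\rangle$. Indeed, $\beta S_j$ then has no factor $S_i$, so it is a shift of $S_j$. After composing with a power of $T_j$, we may assume $\beta S_j=S_j$. Now $\beta S_i$ has exactly one factor $S_i$, in degree zero. It has no morphisms of degree at most zero to or from $S_j$. So it lies in the heart and has no subobject or quotient $S_j$, which forces $\beta S_i=S_i$. Now apply (B3).

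Suppose $n_2=0$. If $i=2$, then $\beta P_2$ is built from $P_2$ and shifts of $S_1$. These are mutually orthogonal, so indecomposability gives $\beta P_2=P_2$. The vertex is therefore the minimal one.

If $i=1$, choose $k$ so that $P'=T_1^k\beta P_1$ has the least possible number $n$ of factors $S_1$. By (7), both values of $q$ are at least $n-\frac12$, hence equal to $n$. So the total cohomology of $P'$ is $P_1\oplus S_1^n$. The middle column of the spectral sequence, together with the identity, gives
$$1=\dim\operatorname{Hom}^*(P',P')\ge2n+1.$$
Thus $P'=P_1$, and the vertex is adjacent to the minimal one. ∎

### 6.2 Proof of Proposition 6

For $0<\epsilon\le1$, put $Z^\epsilon=\epsilon\operatorname{Re}Z_0+i\operatorname{Im}Z_0$. Transport the germ by $\operatorname{diag}(\epsilon,1)$, and consider the mass of $G$ on the slice at $Z^\epsilon$. Write $\angle(p,q)$ for the distance in the link between the directions of $p$ and $q$.

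Call $\epsilon$ *bad* if the slice contains nonzero points $p,q$ with
$$m(p)<m(0),\qquad m(q)\le m(0),\qquad\angle(p,q)\ge\pi.$$
By radial convexity, these points may be scaled towards the apex. We show that a counterexample makes every $\epsilon$ bad, and that small $\epsilon$ are not bad.

**Step 1: a gap in the angles.** For each $c>0$ there is $\eta>0$ such that
$$m(p)\le m(0)-c|p|,\quad m(q)\le m(0)\quad\Longrightarrow\quad\angle(p,q)\notin[\pi-\eta,\pi).\tag{9}$$
Indeed, scale both points to radius $r$. If the angle lies in this range, the geodesic between them avoids the apex. By Proposition 4 its midpoint has mass at most $m(0)-cr/2$. That midpoint has radius at most $r\sin(\eta/2)$. For small $\eta$ this contradicts Lemma 2(d).

The number $\eta$ is locally uniform in $\epsilon$. So the condition $\angle\ge\pi$ persists under all the deformations below.

**Step 2: a counterexample makes $\epsilon=1$ bad.** The slice is a chart of $\mathfrak D$ at $b$, with the same tangent cone. The Gram matrix of $Z_0+z$ is at most the identity, so normalising the frame can only increase mass.

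Take the two points at distance $r$ from $b$ on the supposed geodesic. By radial convexity they satisfy the hypotheses of (9), with $c$ independent of $r$. Their angle is at least $\pi-o(1)$. By (9) it is at least $\pi$ for small $r$.

**Step 3: uniform descent.** For a regular direction $\tau$ over $z$, the derivative of mass at the apex is
$$g_\epsilon(\tau)=\sum_{A\text{ light}}|z(A)|+\sum_{A\text{ heavy}}\operatorname{Re}\bigl(e^{-i\pi\psi_A}z(A)\bigr).\tag{10}$$
Here the sums run over stable factors, and $\psi_A$ is the limit phase. This function is convex on regular straight segments, and hence continuous.

We claim that there is $c_0>0$, independent of $\epsilon$, with the following property. If $\epsilon$ is bad, there are two regular unit directions at distance at least $\pi$ on which $g_\epsilon\le-c_0$.

Choose a radius $r_\epsilon$ on which $|z(u)|\le\frac12|Z^\epsilon(u)|$ for all heavy $u$. At regular points of this ball,
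$$\operatorname{Re}Z^\epsilon(w)\ge\frac12\sum_{A\text{ heavy}}|Z^\epsilon(A)|\ge\frac12|\operatorname{Im}Z_0(G)|>0.$$
The same bound holds for $w_0$ at the other orthogonal points, by taking limits. Proposition 5 then gives a lower bound $\lambda>0$ for the slope away from the apex, independent of $\epsilon$.

Take a bad pair with $|q|<r_\epsilon/2$. After a small move we have $m(q)<m(0)$. Apply (B4), with constant $\lambda/2$, to the closed set
$$\{q':|q'|\le r_\epsilon,\ m(q')\le m(q),\ \angle(p,q')\ge\pi\}.$$
By (9), the angle condition imposes no local constraint. So the resulting point has radius $r_\epsilon$, and mass at most $m(0)-\lambda r_\epsilon/4$.

Repeat with the two roles exchanged, and approximate both points by regular points. Radial convexity proves the claim with $c_0=\lambda/5$.

**Step 4: decreasing $\epsilon$.** The sum $\sum_{A\text{ heavy}}\|v(A)\|$ is bounded independently of $\tau$ and $\epsilon$. For $\epsilon=1$ this follows from (3) and Lemma 2(c). It follows for all $\epsilon$ because the $GL_2^+$-action preserves stable factors. By (10), the light sum is also uniformly bounded on unit directions with $g_\epsilon\le0$.

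Now apply $\operatorname{diag}(\mu,1)$ to the charge and to the two directions from Step 3. Their values in (10) change by $O(1-\mu)$, with a uniform constant. By (9), $\mu\epsilon$ is bad for all $\mu$ in a fixed interval $[\mu_0,1]$, where $\mu_0<1$. Hence every $\epsilon\in(0,1]$ is bad.

**Step 5: small $\epsilon$.** As $\epsilon\to0$, all heavy limit phases tend to $\frac12+\mathbb Z$. For a direction $z=x+iy$ in the chamber $\beta$, put
$$F(y)=y_1\xi_1(\beta)+y_2\xi_2(\beta),$$
where $y_1,y_2>0$ are the values of $y$ on the simple roots. By (10), uniformly for $|z|\le1$,
$$g_\epsilon(x+iy)\ge F(y)-o(1),\qquad g_\epsilon(iy)=F(y)+o(1).$$

Take $\epsilon$ small, and perturb each of the two directions from Step 3 into a chamber. Then $F(y)\le-c_0/2$, so some $\xi_i\le-\frac13$. First shrink $x$ to zero. Then move $y$ linearly towards the $i$th fundamental weight. Throughout, $g_\epsilon$ stays below a negative constant, by convexity and the two estimates above.

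By (9), the two directions stay at distance at least $\pi$. They converge to two negative vertices, which contradicts Lemma 7. ∎

## 7. Proofs of the theorems

### Proof of Theorem A

By (B5), it suffices to show that the covering $\widetilde{\mathfrak D}\to\mathfrak M$ is injective. Suppose it is not. Join two distinct lifts of a generic $\sigma\in\mathfrak M$ by a geodesic $\gamma$ in $\widehat{\mathfrak D}$, with initial velocity $\zeta$. It passes through finitely many $A_2$ points.

The initial derivative of $|Z(u)|^2$ is the quadratic form
$$2\operatorname{Re}\bigl(\overline{Z(u)}\,\zeta(u)\bigr).$$
It is a nonzero bilinear pairing between $\Pi$ and $\Pi^\perp$, so it is positive on some isotropic vector.

Roots accumulate projectively at every isotropic direction. To see this, let $e\in\Lambda$ be isotropic. Choose $a\in e^\perp\cap\Lambda$ with $a^2\ne0$, and a root $\delta$ with $(\delta,e)\ne0$. Such a root exists because line bundles span $\Lambda\otimes\mathbb Q$. The roots
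$$\delta+n(\delta,e)a-n(\delta,a)e-\tfrac12n^2a^2(\delta,e)e$$
converge projectively to $e$, and rational isotropic directions are dense.

So we can choose a root $\delta$ for which $|Z(\delta)|$ initially increases strictly, and which is killed at none of the $A_2$ points on $\gamma$. By (B1), let $G$ be a $\sigma$-stable spherical object of class $\delta$.

Along $\gamma$, the mass of $G$ is continuous, initially increases, and has equal values at the endpoints. Consider the first point at which it attains its maximum. This is an interior point of $\gamma$. By Proposition 4 it is not orthogonal. By Proposition 6 it is not an $A_2$ point. This contradiction proves the theorem. ∎

### Proof of Theorem B

Now every point of $\widehat{\mathfrak D}$ is orthogonal. There are no roots of rank zero: if $C\in\operatorname{NS}(X)$ had $C^2=-2$, the roots $(0,C,-1)$ and $(1,0,1)$ would have pairing $1$. Hence every effective divisor has nonnegative square.

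Let $\Phi$ be an autoequivalence. Only countably many light stable objects $S$ occur in the germs. Choose $x\in X$ near which every $\Phi^{-1}S$ is a sum of shifted vector bundles. A nonzero composite from $\mathcal O_x$ to $\mathcal O_x[n]$ through such an object must have $n=2$. So $G=\Phi\mathcal O_x$ is admissible.

Its class $v$ is isotropic, so its mass is positive everywhere. Since $m=Z(w_\Pi)\le\sqrt2\,|w_\Pi|$, Proposition 5 gives
$$\operatorname{slope}\ge m/\sqrt2.$$
By (B4), $\inf m=0$. Choose a generic $\sigma\in\operatorname{Stab}^\dagger(X)$, with orthonormal frame, at which $m<1/4$.

Suppose a stable factor of $G$ had a root $u$ as its class. Decomposing along $\Pi\oplus\Pi^\perp$ gives
$$|(u,v)|\le|Z(v)|\left(|Z(u)|+\sqrt{2+|Z(u)|^2}\right)<1.$$
Then $\Phi^{-1}u$ would be a root of rank zero, which is impossible. So $G$ has no spherical stable factor, and it is stable by (B2).

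Put $\sigma'=\Phi^{-1}\sigma$, so that $\mathcal O_x$ is $\sigma'$-stable. Let $E$ be a different $\sigma'$-stable object of the same class and phase. Stability, Serre duality and $\chi(E,\mathcal O_x)=0$ give $\operatorname{Hom}^*(E,\mathcal O_x)=0$. So all cohomology sheaves of $E$ are torsion.

A nonzero torsion sheaf has $v^2\ge0$, and hence $\hom^1\ge2$. The middle column of the hyper-Ext spectral sequence gives
$$\sum_n\hom^1(\mathcal H^nE,\mathcal H^nE)\le\hom^1(E,E)=2.$$
Thus $E$ is a shifted sheaf of class $(0,0,1)$, that is, $E=\mathcal O_{x'}[2n]$.

By (B1), these objects form a connected projective surface. So $n=0$ throughout the family, and the support map is an injective morphism from that surface to $X$. It is therefore surjective. All point sheaves are then $\sigma'$-stable of the same phase, so $\sigma'\in\operatorname{Stab}^\dagger(X)$. Hence $\Phi$ preserves this component.

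Finally, let $G$ be spherical. Wherever its mass is positive, Proposition 5 gives slope at least $\sqrt2$. By (B4), its mass vanishes at some point of $\widehat{\mathfrak D}$. Along a regular ray from that point, all its stable factors are shifts of the mutually orthogonal objects $S_i$. Since $G$ is indecomposable and has no negative self-extensions, it is a shift of a single $S_i$. So it is stable. ∎

## References

[Al] D. Allcock, *Completions, branched covers, Artin groups and singularity theory*, Duke Math. J. 162 (2013).

[BB] A. Bayer and T. Bridgeland, *Derived automorphism groups of K3 surfaces of Picard rank 1*, Duke Math. J. 166 (2017); arXiv:1310.8266.

[BDL] A. Bapat, A. Deopurkar and A. Licata, *A Thurston compactification of the space of stability conditions*, arXiv:2011.07908.

[BM] A. Bayer and E. Macrì, *Projectivity and birational geometry of Bridgeland moduli spaces*, J. Amer. Math. Soc. 27 (2014).

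[BPPW] N. Broomhead, D. Pauksztello, D. Ploog and J. Woolf, *Partial compactification of stability manifolds by massless semistable objects*, arXiv:2208.03173.

[Br] T. Bridgeland, *Stability conditions on K3 surfaces*, Duke Math. J. 141 (2008).

[BT] C. Brav and H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).

[Ek] I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974).

[HMS] D. Huybrechts, E. Macrì and P. Stellari, *Stability conditions for generic K3 categories*, Compos. Math. 144 (2008).

[IU] A. Ishii and H. Uehara, *Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces*, J. Differential Geom. 71 (2005).

[Mo] D. Morrison, *On K3 surfaces with large Picard number*, Invent. Math. 75 (1984).

[OAI] OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint, 23 September 2026, github.com/openai/math.

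[PP] D. Panov and A. Petrunin, *Ramification conjecture and Hirzebruch's property of line arrangements*, Compos. Math. 152 (2016).

[ST] P. Seidel and R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).

[SY] Y. Sekiya and K. Yamaura, *Tilting theoretical approach to moduli spaces over preprojective algebras*, arXiv:1008.4451.
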